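\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm,enumitem}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title{Dirichlet's theorem on hypersurfaces of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a smooth projective hypersurface over $\Q$ of degree $d\ge3$ and large dimension, every irrational real point has infinitely many rational approximations lying on the hypersurface with error $O(q^{-2/(d+1)})$. This exponent is optimal when $d\equiv3\pmod 4$; in particular, the Dirichlet exponent for cubics is $1/2$. For even $d$ the optimal exponent tends to $2/d$ with the dimension. These results extend the Dirichlet theorem on spheres of~\cite{KMe} to higher degree.
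\end{abstract}

\maketitle

\section{Introduction}

This paper studies how well \emph{every} real point of a hypersurface can be approximated by rational points of that hypersurface. Such questions of intrinsic approximation have mostly been treated for varieties with a transitive group action. See~\cite{KMe,AG,Sar} for spheres, \cite{FKMS2,HSS} for quadrics, and~\cite{GGN,Pf} for other homogeneous varieties. For general manifolds, \cite{FKMS1} bounds the intrinsic Dirichlet exponent from above, and~\cite{MR} limits the approximation of algebraic points. Lower bounds require the construction of rational points, and in degree at least three there is in general no group to supply them.

Our model is the theorem of Kleinbock and Merrill, whose solutions were counted for almost every point by Alam and Ghosh~\cite{AG}.

\begin{theorem}[\cite{KMe}, Theorem 1.1]\label{thm:KM}
Each point $\alpha$ of the unit sphere $\mathbb S^n$ satisfies $\norm{\alpha-\bm p/q}\ll_n q^{-1}$ for infinitely many pairs $(\bm p,q)$ with $\bm p/q\in\mathbb S^n$.
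\end{theorem}

Let $F\in\Z[x_0,\dots,x_n]$ be a form of degree $d\ge3$ defining a smooth hypersurface $X\subseteq\PP^n$. We identify $\R^n$ with the chart $x_0\neq0$, and write rational points as $\bm p/q$ with $\bm p\in\Z^n$ and $q\ge1$. A point $\alpha\in X\cap\R^n$ is \emph{irrational} if $\alpha\notin\Q^n$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $n\ge n_0(d)$. For every irrational $\alpha\in X\cap\R^n$ there is $C=C(F,\alpha)$ such that
\[
\norm{\alpha-\frac{\bm p}{q}}\le\frac{C}{q^{2/(d+1)}}
\]
for infinitely many rational points $\bm p/q\in X$. Moreover, for all but finitely many $\alpha$ one can choose $C$ so that, for every large $Q$, some $\bm p/q\in X$ with $q\le Q$ lies within $CQ^{-2/(d+1)}$ of $\alpha$.
\end{theorem}

In even degree the exponent can be raised.

\begin{theorem}\label{thm:even}
Let $d\ge4$ be even, let $0<\theta<2/d$ and let $n\ge n_0(d,\theta)$. For every irrational $\alpha\in X\cap\R^n$ there are infinitely many $\bm p/q\in X$ with $\norm{\alpha-\bm p/q}\ll q^{-\theta}$.
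\end{theorem}

These exponents are matched by examples.

\begin{theorem}\label{thm:sharp}
Let $d,n\ge3$.
\begin{enumerate}[label=(\roman*),font=\normalfont]
\item There are a smooth $X$ and an irrational $\alpha\in X\cap\R^n$ such that $\norm{\alpha-\bm p/q}\gg_\varepsilon q^{-2/d-\varepsilon}$ for all $\bm p/q\in X$ and all $\varepsilon>0$.
\item If $d\equiv3\pmod4$, they can be chosen so that $\norm{\alpha-\bm p/q}\gg q^{-2/(d+1)}$ for all $\bm p/q\in X$.
\end{enumerate}
\end{theorem}

Let $\lambda(d,n)$ be the supremum of the exponents that are attained infinitely often for every smooth $X$ of degree $d$ in $\PP^n$ and every irrational $\alpha\in X\cap\R^n$. The three theorems give
\[
\lambda(d,n)=\frac2{d+1}\quad(d\equiv3\bmod4,\ n\ge n_0(d)),\qquad
\lim_{n\to\infty}\lambda(d,n)=\frac2d\quad(d\text{ even}).
\]
Both values equal $1/\lceil d/2\rceil$, which for $d=2$ is the exponent in Theorem~\ref{thm:KM}. For $d\equiv1\pmod 4$ and large $n$ we obtain only $2/(d+1)\le\lambda(d,n)\le2/d$. The bounds $n_0$ are computable but large, and we have not tried to optimize them.

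We know of no earlier Dirichlet theorem with an optimal exponent for the smooth hypersurfaces of a given degree $d\ge3$. Birch's theorem~\cite{Bir} gives density of the rational points when $n$ is large. His count suggests the exponent $(n+1-d)/(n-1)$ at a typical point. Thus, unlike on quadrics, the worst points behave far worse than the counting heuristic predicts.

The proof applies the circle method in thin boxes which are far from the origin, using Birch's form of Weyl's inequality. The shape of a box is chosen so that the Taylor terms of $X$ of small Hessian rank are nearly linear on it. This rests on the classical linearity of the fibres of a gradient map (see~\cite{HN}). The position of the box is chosen by the quantitative non-divergence theorem of Kleinbock and Margulis~\cite{KMa}, an idea used in~\cite{BDV,Ber} to find rational points \emph{near} manifolds. The obstructions to non-divergence are then controlled by the finiteness of the Gauss map and, for Theorem~\ref{thm:even}, by a theorem of Schmidt. The example in Theorem~\ref{thm:sharp}(ii) adapts the familiar holes around rational points of a sphere (see~\cite{Sar}) to an irrational point.

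\section{Main results}\label{sec:main}

Fix $0<\theta<2/d$ and put $\kappa=(1-\theta d/2)/4$. The parameter $H$ tends to infinity, possibly along a sequence, and $\delta=\delta(H)$ satisfies $\delta\ge H^{-\theta}$ and $\delta\to0$. We set $Y=H\delta$. Then
\begin{equation}\label{eq:room}
H\delta^{d/2}\ge H^{4\kappa}.
\end{equation}
Implied constants never depend on $H$, and $e(x)=e^{2\pi ix}$.

\subsection{Integer zeros in thin boxes}

The following theorem produces rational points. Mild singularities are allowed so that it applies to linear sections of $X$.

\begin{theorem}\label{thm:box}
For each $r\ge0$ there is an integer $R=R(d,\theta,r)$ with the following property. Let $F$ be an integral form of degree $d$ in $N\ge R$ variables such that $\{\nabla F=0\}\subseteq\mathbb C^N$ has dimension at most $2$. For each $H$ in a sequence, let $A=A_H\in\mathrm{GL}_N(\R)$ and $\Delta=\Delta_H\in[H^d\delta^d,H^d\delta^2]$ be given, and put $\Lambda=A^{-1}\Z^N$. Assume that
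\begin{enumerate}[label=(\roman*),font=\normalfont]
\item $A$ maps the unit ball into the $O(Y)$-neighbourhood of a segment of length $O(H)$, and $|\det A|\gg Y^NH^{-r}$;
\item the covering radius of $\Lambda$ tends to $0$;
\item the forms $G_H=\Delta^{-1}F\circ A$ converge to a form $G$ having a real zero $z_0$ with $\nabla G(z_0)\ne0$;
\item either $\Hess G(z_0)$ has rank at least $R$, or else $\Lambda$ has covering radius $O(1/Y)$ and $\Delta\le Y^{d+1}H^{-3\kappa}$.
\end{enumerate}
Then, for any neighbourhood $\mathcal U$ of $z_0$, the set $A\mathcal U$ contains an integer zero of $F$ for infinitely many $H$ in the sequence.
\end{theorem}

\subsection{Lattices attached to a point of $X$}

Put $f(\bm x)=F(1,\bm x)$ and fix $\alpha\in X\cap\R^n$. Let $T\subseteq\R^n$ be the tangent space at $\alpha$ and $\nu$ a unit normal. For small $u\in T$ and $s\in\R$ we have
\begin{equation}\label{eq:graph}
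f(\alpha+u+s\nu)=h(u,s)\,(s-\varphi(u)),
\end{equation}
where $h$ and $\varphi$ are analytic and $h(0,0)\ne0$. Write
\[
\varphi=\varphi_j+\varphi_{j+1}+\cdots,\qquad \varphi_j\neq0,
\]
with $\varphi_i$ homogeneous of degree $i$, and put $\varphi_i=0$ for $i<j$. We call $j=j(\alpha)$ the \emph{contact order}. It is the multiplicity at $\alpha$ of the tangent hyperplane section, so $2\le j\le d$. Fix a closed ball $B\subseteq T$ on which each $\Hess\varphi_i$, $2\le i\le d$, has its maximal rank.

Give $\bm\ell\in\R^{n+1}$ the coordinates $(a,\bm b,c)\in\R\oplus T\oplus\R$ defined by
\[
\bm\ell\cdot(1,\alpha+u+s\nu)=a+\bm b\cdot u+cs .
\]
Set $\rho=H\delta^{1+(d-j)/2}$ and $\tau=H\delta^d$, and define the invertible linear map
\[
J_u\bm\ell=\bigl(H(a+\bm b\cdot u+c\varphi(u)),\ \rho(\bm b+c\nabla\varphi(u)),\ \tau c\bigr).
\]
By~\eqref{eq:room}, both $\rho$ and $H\tau$ tend to infinity. Let
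\[
\mu(H)=\inf_{w}\ \sup_{u\in\delta B}\norm{J_uw},
\]
where $w$ runs over the nonzero decomposable elements of $\bigwedge^m\Z^{n+1}$, $1\le m\le n+1$.

\begin{theorem}\label{thm:points}
Let $n\ge n_0(d,\theta)$. If $\mu(H)\to\infty$ along a sequence, then for infinitely many $H$ in that sequence there is $\bm p/q\in X$ with $q\le2H$ and $\norm{\alpha-\bm p/q}\ll\delta$.
\end{theorem}

To apply this we must understand when $\mu$ stays bounded. Let $\bm e_a,\bm e_c$ be the vectors with coordinates $(1,0,0)$ and $(0,0,1)$, so that $\bm e_c$ defines the tangent hyperplane at $\alpha$. Every multivector is uniquely of the form
\[
w=w_0+\bm e_a\wedge w_a+\bm e_c\wedge w_c+\bm e_a\wedge\bm e_c\wedge w_{ac},\qquad w_0,w_a,w_c,w_{ac}\in\textstyle\bigwedge T .
\]

\begin{proposition}\label{prop:covol}
Suppose that, along a sequence of $H$, nonzero $w=w_H\in\bigwedge^m\Z^{n+1}$ satisfy $\sup_{u\in\delta B}\norm{J_uw}\ll1$. Then $w_0,w_a,w_{ac}\to0$, and
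\[
1\ll\norm w\ll\frac1{H\delta^j\rho^{m-1}},\qquad \norm{w_a}\ll\frac1{H\rho^{m-1}} .
\]
If $j\ge3$, then also $\norm{w\wedge\bm e_c}\ll(H\delta\rho^{m-1})^{-1}$.
\end{proposition}

\subsection{Two geometric lemmas}

The first collects consequences of the finiteness of the Gauss map.

\begin{lemma}\label{lem:gauss}
\leavevmode
\begin{enumerate}[label=(\roman*),font=\normalfont]
\item If $U\subseteq\PP^n$ is a linear subspace of codimension $c$, the gradient of $F|_U$ vanishes on a set of dimension at most $c-1$. In particular $X$ contains no linear subspace of dimension greater than $(n-1)/2$.
\item The points of $X$ of contact order at least $3$ are finite in number and algebraic.
\item If $\alpha$ is irrational and its tangent hyperplane is rational, then $j(\alpha)\le\lceil d/2\rceil$.
\end{enumerate}
\end{lemma}

\begin{proof}
The partial derivatives of $F$ have no common zero, so the Gauss map of $X$ is finite. It maps the set in (i) into the $(c-1)$-dimensional space of hyperplanes containing $U$. The second assertion of (i) is the case $U\subseteq X$.

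The points in (ii) form a subvariety defined over $\Q$ on which the differential of the Gauss map vanishes. The map is constant on each irreducible component, so the components are points.

In (iii), $\alpha$ lies in a finite fibre defined over $\Q$. Hence it has a conjugate $\alpha'\neq\alpha$ with the same tangent hyperplane $\Pi$ and the same contact order $j$. The partial derivatives of $F|_\Pi$ have degree $d-1$ and vanish to order at least $j-1$ at both points. By (i) they do not all vanish on the line through $\alpha$ and $\alpha'$, so $2(j-1)\le d-1$.
\end{proof}

The second is classical, and we recall its proof.

\begin{lemma}\label{lem:fibre}
Let $\psi$ be a real form of degree $i\ge2$, let $z$ be a point at which $\Hess\psi$ has maximal rank, and let $L=\ker\Hess\psi(z)$. Then $\nabla\psi$ is constant on $z+L$, and $\psi$ vanishes on $L$.
\end{lemma}

\begin{proof}
Near $z$ the map $\nabla\psi$ has constant rank, so it is a submersion onto a submanifold $M$. At every point of the fibre through $z$, the image of the Hessian is the tangent space of $M$ at $\nabla\psi(z)$. The Hessian is symmetric, so its kernel is $L$ all along the fibre. The fibre is therefore open in $z+L$, and the polynomial map $\nabla\psi$ is constant on $z+L$. For $l\in L$, divide $\nabla\psi(z+tl)=\nabla\psi(z)$ by $t^{i-1}$ and let $t\to\infty$. This gives $\nabla\psi(l)=0$, whence $\psi(l)=0$.
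\end{proof}

\section{Proof of Theorem~\ref{thm:box}}

Put $K=(N-2)/((d-1)2^{d-1})$. We use the following form of Weyl's inequality, from~\cite[\S\S2--3]{Bir}; see also~\cite[\S3]{BP}. Its proof differences the phase $d-1$ times, so it is uniform in the terms of lower degree.

\begin{lemma}[Birch]\label{lem:weyl}
Let $1\le M\le Y$, and suppose that no fraction $a/b$ with $1\le b\le M$ satisfies $|\beta-a/b|\le MY^{-d}$. Then for every real polynomial $g$ of degree less than $d$ and every coordinate cube $\mathcal C$ of side $Y$,
\[
\sum_{\bm x\in\mathcal C\cap\Z^N}e(\beta F(\bm x)+g(\bm x))\ll_{F,\varepsilon}Y^{N+\varepsilon}M^{-K}.
\]
\end{lemma}

Taking side $b$ and $M=b-1$ shows that, for $\gcd(a,b)=1$ and all $\bm\ell\in\Z^N$,
\begin{equation}\label{eq:complete}
S_{a,b}(\bm\ell):=b^{-N}\sum_{\bm x\bmod b}e\Bigl(\frac{aF(\bm x)+\bm\ell\cdot\bm x}{b}\Bigr)\ll b^{1-K}.
\end{equation}
Put $r'=\lceil(r+2)/\kappa\rceil$. Choose $R>d^{2^d}+2$ so large that, for $N\ge R$,
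\begin{equation}\label{eq:R}
\kappa(R-r')\ge r'+4,\qquad K\ge r'+4,\qquad \kappa K\ge r+d+3 .
\end{equation}

\subsection{Most directions of $\Lambda$ are short}

Let $v_1,\dots,v_N$ be a reduced basis of $\Lambda$, so that $\prod\norm{v_i}\asymp|\det A|^{-1}$. By (i), the ball of radius $1/Y$ contains $O(H)$ points of $\Lambda$. Hence $\prod\max(1,(Y\norm{v_i})^{-1})\ll H$, and
\[
\prod_i\max(1,Y\norm{v_i})\ll HY^N|\det A|^{-1}\ll H^{r+1}.
\]
Call $i$ \emph{short} if $\norm{v_i}\le H^\kappa/Y$. For large $H$ at most $r'$ indices are not short.

Pass to a subsequence along which the set of short indices is constant and the unit vectors $\bm e_i=v_i/\norm{v_i}$ converge. Their limits are linearly independent. Write $\partial_i$ for the derivative in the direction $\bm e_i$. Shrink $\mathcal U$ to a ball about $z_0$ on which $\nabla G\ne0$ and on which one of the following holds for all large $H$.
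\begin{enumerate}[label=(\Alph*)]
\item There is a set $I$ of $R-r'$ short indices such that the functions $\partial_iG_H$, $i\in I$, are part of a bounded coordinate system on $\mathcal U$ with Jacobian $\gg1$.
\item We have $\norm{v_i}\ll1/Y$ for all $i$, $\Delta\le Y^{d+1}H^{-3\kappa}$, and $|\partial_{i_0}G_H|\asymp1$ on $\mathcal U$ for some $i_0$.
\end{enumerate}
The first alternative in (iv) gives (A) by the inverse function theorem, and the second gives (B).

Fix a smooth $W\ge0$ with compact support in $\mathcal U$ and $W(z_0)>0$. Put
\[
S(\beta)=\sum_{\bm x\in\Z^N}W(A^{-1}\bm x)\,e(\beta F(\bm x)).
\]
We shall show that $\int_0^1S(\beta)\,d\beta$ is asymptotic to a positive multiple of $|\det A|/\Delta$, which proves the theorem.

The major arcs consist of the points $\beta=a/b+\gamma/\Delta$ modulo $1$ with
\[
\gcd(a,b)=1,\qquad b\le H^\kappa,\qquad|\gamma|\le H^\kappa\Delta Y^{-d}.
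\]
By~\eqref{eq:room} we have $Y\ge H^{4\kappa}$, so these arcs are disjoint.

\subsection{Minor arcs}

Cover $A\mathcal U$ by $O(H)$ disjoint coordinate cubes of side $Y$. On each of them write $W(A^{-1}\bm x)=\int\widehat W(\xi)e(\xi\cdot A^{-1}\bm x)\,d\xi$, and apply Lemma~\ref{lem:weyl} with $M=H^\kappa$. Outside the major arcs this gives $S(\beta)\ll Y^NH^{2-\kappa K}$. Since $|\det A|/\Delta\gg Y^NH^{-r-d}$, this is $o(|\det A|/\Delta)$ by~\eqref{eq:R}.

\subsection{Major arcs}

Put $P=(1+|\gamma|)^{1/2}$. We claim that on the major arcs
\begin{equation}\label{eq:dom}
S(a/b+\gamma/\Delta)\ll|\det A|\,b^{-3}P^{-4}.
\end{equation}
Poisson summation in each residue class modulo $b$ gives
\[
S\Bigl(\frac ab+\frac\gamma\Delta\Bigr)=|\det A|\sum_{\bm\ell\in\Z^N}S_{a,b}(\bm\ell)\,\mathcal I(A^t\bm\ell/b),\qquad
\mathcal I(\xi)=\int W(z)e(\gamma G_H(z)-\xi\cdot z)\,dz .
\]
Split $W$ by a smooth partition of unity into pieces supported in balls of radius $\asymp1/P$ inside $\mathcal U$. After such a ball is rescaled to unit size, the phase is a linear function plus a function with bounded derivatives. Integration by parts therefore gives
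\[
\mathcal I(\xi)\ll\int_{\mathcal U}\bigl(1+P^{-1}\norm{\gamma\nabla G_H(z)-\xi}\bigr)^{-4N}dz .
\]
As $\bm\ell$ runs over $\Z^N$, so does the vector $(A^t\bm\ell\cdot v_i)_i$. Hence, by~\eqref{eq:complete},
\begin{equation}\label{eq:product}
\frac{S(a/b+\gamma/\Delta)}{|\det A|}\ll b^{1-K}\int_{\mathcal U}\prod_{i=1}^N\Theta_i(\partial_iG_H(z))\,dz,
\end{equation}
where
\[
\Theta_i(s)=\sum_{k\in\Z}\Bigl(1+\frac1P\Bigl|\gamma s-\frac k{b\norm{v_i}}\Bigr|\Bigr)^{-4}\ll1+bP\norm{v_i}.
\]
Since $|\gamma|\le H^\kappa\delta^{2-d}$, we get $P\ll YH^{-7\kappa/2}$ from~\eqref{eq:room}. So for short $i$
\begin{equation}\label{eq:short}
bP\norm{v_i}\ll H^{-\kappa}\ll P^{-\kappa},
\end{equation}
and $\Theta_i\ll1$. The other indices contribute a factor $O((bP)^{r'})$, by (ii). This proves~\eqref{eq:dom} when $|\gamma|\le1$, so assume $|\gamma|>1$.

In case (A), note that $\Theta_i$ has period $(b\norm{v_i}|\gamma|)^{-1}$ and integral $O(P/|\gamma|)$ over a period. For $i\in I$, its integral over a bounded interval is thus
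\[
\ll(1+b\norm{v_i}|\gamma|)\frac P{|\gamma|}\ll\frac1P+bP\norm{v_i}\ll P^{-\kappa}
\]
by~\eqref{eq:short}. Using the coordinates in (A), we bound~\eqref{eq:product} by $b^{1-K}(bP)^{r'}P^{-\kappa(R-r')}$. Now~\eqref{eq:dom} follows from~\eqref{eq:R}.

In case (B) every index is short, and $b\norm{v_{i_0}}|\gamma|\ll H^{-\kappa}$. On $\mathcal U$, the distance from $\gamma\partial_{i_0}G_H$ to $(b\norm{v_{i_0}})^{-1}\Z$ is therefore $\gg|\gamma|$. The factor with index $i_0$ in~\eqref{eq:product} is then $O(P^{-4})$, and~\eqref{eq:dom} follows again.

For fixed $a,b,\gamma$, the quotient $S(a/b+\gamma/\Delta)/|\det A|$ is a combination of Riemann sums over the cosets of $b\Lambda$. By (ii) and (iii) it tends to $S_{a,b}(0)\int We(\gamma G)$. Dominated convergence, justified by~\eqref{eq:dom}, now gives
\[
\frac{\Delta}{|\det A|}\int_0^1S(\beta)\,d\beta\longrightarrow\mathfrak S\int_\R\int We(\gamma G)\,dz\,d\gamma=\mathfrak S\int_{G=0}\frac{W}{\norm{\nabla G}},
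\]
where $\mathfrak S=\sum_b\sum_aS_{a,b}(0)$ is the singular series of $F$. The last integral is positive.

The series $\mathfrak S$ converges absolutely, so it is positive provided $F$ has a nonsingular zero over every $\Q_p$ (see~\cite[\S7]{Bir}). By Bertini's theorem, $F$ restricts to a nonsingular form on a general rational subspace of codimension $2$. Every form of degree $d$ in more than $d^{2^d}$ variables has a nontrivial zero over $\Q_p$, by~\cite{Woo}. This supplies the required zeros, and the theorem is proved.\qed

\section{Proof of Theorem~\ref{thm:points} and Proposition~\ref{prop:covol}}

We need the following consequence of quantitative non-divergence.

\begin{theorem}[\cite{KMa}, Proposition 3.4 and Theorem 5.2]\label{thm:nondiv}
Let $N\ge1$, and let $\mathcal F$ be a finite-dimensional space of real analytic functions near $0\in T$. There are a neighbourhood $\Omega$ of $0$ and a constant $c_0>0$ with the following property. Let $B'\subseteq\Omega$ be a ball, and let $g$ be a $\mathrm{GL}_N(\R)$-valued map all of whose minors lie in $\mathcal F$. Suppose that $\sup_{u\in B'}\norm{g(u)w}\ge1$ for every nonzero decomposable integral multivector $w$. Then there is $u\in B'$ with $\norm{g(u)\bm\ell}\ge c_0$ for all nonzero $\bm\ell\in\Z^N$.
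\end{theorem}

The minors of the maps $J_u$ lie in one such space $\mathcal F$, independent of $H$.

\begin{proof}[Proof of Theorem~\ref{thm:points}]
\emph{A Taylor term of large rank.} Put $s_1=0$ and, for $2\le i\le d$,
\[
R_i=2s_{i-1}+R(d,\theta,2s_{i-1}+2),\qquad s_i=s_{i-1}+R_i .
\]
Let $n_0(d,\theta)=2s_d+6$, and let $\varrho_i$ be the maximal rank of $\Hess\varphi_i$.

Suppose that $\varrho_i<R_i$ for all $i\le d$. By Lemma~\ref{lem:fibre}, $\varphi_2,\dots,\varphi_d$ vanish on a subspace of $T$ of dimension at least $n-1-s_d$. On that subspace $f(\alpha+u)=O(\norm u^{d+1})$ by~\eqref{eq:graph}, so $f(\alpha+u)=0$. This contradicts Lemma~\ref{lem:gauss}(i). Hence there is a least $k\le d$ with $\varrho_k\ge R_k$. Put $s=s_{k-1}$.

\emph{The box.} Apply Theorem~\ref{thm:nondiv} to $g(u)=\mu(H)^{-1/(n+1)}J_u$ on $\delta B$. We obtain $u_H=\delta z_H$, with $z_H\in B$, such that
\begin{equation}\label{eq:dual}
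\min_{0\neq\bm\ell\in\Z^{n+1}}\norm{J_{u_H}\bm\ell}\to\infty .
\end{equation}
Let $\alpha_H=\alpha+u_H+\varphi(u_H)\nu$ and
\[
L_H=\bigcap_{2\le i<k}\ker\Hess\varphi_i(z_H),
\]
which has codimension at most $s$ in $T$. (If $k=2$, then $L_H=T$.) Put $\eta=\delta^{(d-j)/2}$. Let $D\colon T\to T$ be the identity on $L_H$ and multiplication by $\eta$ on $L_H^\perp$. For $(t,y,\sigma)\in\R\oplus T\oplus\R$ define
\[
A(t,y,\sigma)=H\bigl(t,\ t\alpha_H+\delta Dy+(\delta\nabla\varphi(u_H)\cdot Dy+\delta^k\sigma)\nu\bigr),\qquad\Delta=H^d\delta^k .
\]
Passing to a subsequence, assume that $z_H\to z\in B$ and $L_H\to L$. We check the hypotheses of Theorem~\ref{thm:box} with $r=2s+2$ and $z_0=(1,0,0)$.

\emph{Hypothesis} (i). On the unit ball $A(t,y,\sigma)=Ht(1,\alpha)+O(Y)$. Since $\eta,\delta^k\ge\delta^d\ge H^{-2}$,
\[
|\det A|\ge H^{n+1}\delta^{n-1}\eta^s\delta^k\ge Y^{n+1}H^{-2s-2}.
\]

\emph{Hypothesis} (ii). For $\bm\ell$ with coordinates $(a,\bm b,c)$,
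\[
A^t\bm\ell=\bigl(H(a+\bm b\cdot u_H+c\varphi(u_H)),\ H\delta D(\bm b+c\nabla\varphi(u_H)),\ H\delta^kc\bigr).
\]
As $H\delta\eta=\rho$ and $H\delta^k\ge\tau$, we have $\norm{A^t\bm\ell}\ge\norm{J_{u_H}\bm\ell}$. By~\eqref{eq:dual} the first minimum of the dual lattice $A^t\Z^{n+1}$ tends to infinity. By transference, the covering radius of $\Lambda$ tends to zero.

\emph{Hypotheses} (iii) \emph{and} (iv). For bounded $y$ and $\sigma$, equation~\eqref{eq:graph} gives
\[
G_H(1,y,\sigma)=(h(0,0)+o(1))\Bigl(\sigma-\sum_{i=j}^k\delta^{i-k}\Phi_i(y)+O(\delta)\Bigr),
\]
where
\[
\Phi_i(y)=\varphi_i(z_H+Dy)-\varphi_i(z_H)-\nabla\varphi_i(z_H)\cdot Dy .
\]
Let $i<k$. By Lemma~\ref{lem:fibre}, $\nabla\varphi_i$ is constant on $z_H+L_H$. Thus $\Phi_i$ vanishes on $L_H$, and $\Phi_i(y)\ll\eta^2$ in general. Since $\delta^{j-k}\eta^2=\delta^{d-k}\le1$, the forms $G_H$ have bounded coefficients. Along a subsequence they converge to a form $G$, and for $y\in L$
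\[
G(1,y,\sigma)=h(0,0)\bigl(\sigma-\varphi_k(z+y)+\varphi_k(z)+\nabla\varphi_k(z)\cdot y\bigr).
\]
So $z_0$ is a nonsingular zero of $G$. The restriction of $\Hess G(z_0)$ to $L$ has rank at least $\varrho_k-2s\ge R(d,\theta,2s+2)$.

Theorem~\ref{thm:box} now yields integer zeros $(q,\bm p)=A(t,y,\sigma)$ with $1/2\le t\le2$ and $y,\sigma$ bounded. These satisfy $q\le2H$ and $\norm{\alpha-\bm p/q}\ll\delta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:covol}]
For $E\in\mathcal F$ let $E_i$ denote the Taylor term of degree $i$. For fixed $i$ and small $\delta$ we have, uniformly in $E$,
\begin{equation}\label{eq:taylor}
\delta^i\norm{E_i}\ll\sup_{\delta B}|E| .
\end{equation}
Indeed, choose $M\ge i$ so that the $M$-jet determines an element of $\mathcal F$. Then
\[
E(\delta z)=\sum_{l\le M}\delta^lE_l(z)+O\Bigl(\delta^{M+1}\sum_{l\le M}\norm{E_l}\Bigr)\qquad(z\in B),
\]
and all norms on the polynomials of degree at most $M$ are equivalent.

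Let $\iota_u$ denote contraction with $u$ on $\bigwedge T$. Expanding the wedge product gives
\begin{align*}
(J_uw)_0&=\rho^m(w_0+\nabla\varphi\wedge w_c),\\
(J_uw)_{ac}&=H\tau\rho^{m-2}(w_{ac}-\iota_uw_c),\\
(J_uw)_a&=H\rho^{m-1}\bigl(w_a+\iota_uw_0+\nabla\varphi\wedge w_{ac}+\varphi\,w_c-\nabla\varphi\wedge\iota_uw_c\bigr),
\end{align*}
the second line being absent when $m=1$. Apply~\eqref{eq:taylor} to the constant terms. This gives the bound for $w_a$, and shows that $w_0,w_a,w_{ac}\to0$. Since $w$ is integral and nonzero, $1\ll\norm w\asymp\norm{w_c}$.

The term of degree $j$ in the last bracket is
\[
\nabla\varphi_{j+1}\wedge w_{ac}+(\varphi_j(u)-\pi_u)w_c,\qquad\text{where }\pi_u=\nabla\varphi_j(u)\wedge\iota_u .
\]
By Euler's identity $\pi_u^2=j\varphi_j(u)\pi_u$, so the eigenvalues of $\pi_u$ lie in $\{0,j\varphi_j(u)\}$. As $j\ge2$, the operator $\varphi_j(u)-\pi_u$ is invertible whenever $\varphi_j(u)\neq0$. Hence~\eqref{eq:taylor} gives
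\[
\norm{w_c}\ll(H\delta^j\rho^{m-1})^{-1}+\norm{w_{ac}},
\]
and the bound for $\norm w$ follows.

If $j\ge3$, the linear term of the bracket is $\iota_uw_0$. So $\norm{w_0}\ll(H\delta\rho^{m-1})^{-1}$. Finally, $\norm{w\wedge\bm e_c}\le\norm{w_0}+\norm{w_a}$.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:even}}

\begin{lemma}\label{lem:gap}
Let $\alpha$ be irrational and let $\delta(H)$ be defined for all large $H$. If
\[
H\delta^{\lceil d/2\rceil}\to\infty\qquad\text{and}\qquad H^2\delta^{1+(d+j)/2}\to\infty,
\]
then $\limsup_{H\to\infty}\mu(H)=\infty$.
\end{lemma}

\begin{proof}
Otherwise, for every large $H$ there is a primitive $w_H$, of some degree $m$, to which Proposition~\ref{prop:covol} applies. Then $H\delta^j\rho^{m-1}\ll1$. The first hypothesis forces $j>\lceil d/2\rceil$, so $j\ge3$. The second says that $H\delta^j\rho\to\infty$, so $m=1$.

Since $j\le d$, the second hypothesis also gives $\delta^{-1}=o(H^{2/(j+1)})$. Therefore
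\[
\norm{w_H}=o\bigl(H^{(j-1)/(j+1)}\bigr),\qquad\norm{w_H\wedge\bm e_c}=o\bigl(H^{-(j-1)/(j+1)}\bigr).
\]
It follows that the integral bivector $w_H\wedge w_{2H}$ tends to zero, and so vanishes for large $H$. Along the powers of $2$, the vector $\pm w_H$ is thus eventually constant. It is then proportional to $\bm e_c$. So the tangent hyperplane at $\alpha$ is rational, contradicting Lemma~\ref{lem:gauss}(iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\theta=2/(d+1)$ and $n_0(d)=n_0(d,\theta)$. Let
\[
\mathcal E(H)=H^\theta\inf\{\norm{\alpha-\bm p/q}:\bm p/q\in X,\ q\le2H\}.
\]
Suppose that $\mathcal E(H)\to\infty$, and put $\delta=H^{-\theta}\min(\mathcal E(H)^{1/2},\log H)$. Then $H\delta^{(d+1)/2}\to\infty$, which implies both hypotheses of Lemma~\ref{lem:gap}. By Theorem~\ref{thm:points}, $\mathcal E(H)$ is finite and $\mathcal E(H)\ll\mathcal E(H)^{1/2}$ for arbitrarily large $H$. This is a contradiction, so $\liminf\mathcal E(H)<\infty$. As $\alpha$ is irrational, the first assertion follows.

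By Lemma~\ref{lem:gauss}(ii), all but finitely many $\alpha$ have $j=2$. For such $\alpha$, suppose only that $\mathcal E(H)\to\infty$ along a sequence, and define $\delta$ on it as before. Then $H\delta^j\to\infty$, so $\mu(H)\to\infty$ by Proposition~\ref{prop:covol}. We reach the same contradiction. Hence $\limsup\mathcal E(H)<\infty$, which is the second assertion.
\end{proof}

For the points of highest contact we use the following theorem of Schmidt, which for $s=2$ is Roth's theorem.

\begin{theorem}[\cite{Sch}]\label{thm:schmidt}
Let $s\ge2$, and let $\bm\beta\in\R^s$ have algebraic coordinates which are linearly independent over $\Q$. For every $\varepsilon>0$ and all nonzero $\bm x\in\Z^s$,
\[
|\bm x\cdot\bm\beta|\gg_\varepsilon\norm{\bm x}^{-(s-1)-\varepsilon}\qquad\text{and}\qquad\norm{\bm x\wedge\bm\beta}\gg_\varepsilon\norm{\bm x}^{-1/(s-1)-\varepsilon}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:even}]
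Take $\delta=H^{-\theta}$. If $\limsup\mu(H)=\infty$, Theorem~\ref{thm:points} finishes the proof. By Lemma~\ref{lem:gap} and~\eqref{eq:room}, this is so when $j\le d-2$.

Assume then that $j\ge d-1$ and that $\mu$ is bounded. By Lemma~\ref{lem:gauss}, $\alpha$ and $\bm\ell=\nabla F(1,\alpha)$ are algebraic, and the line $\R\bm\ell=\R\bm e_c$ is not rational. Let $V$ be the smallest rational subspace containing $\bm\ell$, so that $\dim V\ge2$.

\emph{Step 1: $\dim V=2$, and $V$ is orthogonal to $(1,\alpha)$.} Along a sequence of $H$ there are decomposable $w$, of a fixed degree $m$, as in Proposition~\ref{prop:covol}. Put $Z=H^3\delta^{d+2}=H\delta^j\rho^2$. Since $d\ge4$, we have $Z\ge H^{12\kappa}$ by~\eqref{eq:room}. Hence $m\le2$. Note also that $\norm w\ll H$.

If $m=2$, the proposition gives
\[
\norm w^2\norm{w\wedge\bm\ell}\ll(H\delta^j\rho)^{-2}(H\delta\rho)^{-1}\le Z^{-2}.
\]
Each standard coordinate of $w\wedge\bm\ell$ is a combination of three coordinates of $\bm\ell$ with integer coefficients $O(\norm w)$. By Theorem~\ref{thm:schmidt}, applied to a basis of their span over $\Q$, it is either zero or $\gg\norm w^{-2-\varepsilon}$. So $w\wedge\bm\ell=0$ for large $H$, and the rational plane represented by $w$ is $V$. Thus $w$ is a nonzero integer multiple of a fixed bivector. Since $w_a,w_{ac}\to0$, both vanish. This says that $V$ is orthogonal to $(1,\alpha)$.

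If $m=1$, the proposition gives $w\wedge\bm\ell\to0$ and
\[
\norm w\norm{w\wedge\bm\ell}^2\ll Z^{-1},\qquad\norm w\,|w\cdot(1,\alpha)|\ll(H^2\delta^d)^{-1}\le H^{-8\kappa}.
\]
If $\dim V\ge3$, three coordinates of $\bm\ell$ are linearly independent over $\Q$. The corresponding coordinates of $w$ are not all zero, because $w\wedge\bm\ell\to0$. The first bound then contradicts Theorem~\ref{thm:schmidt}. So $\dim V=2$, and $w\in V$ for large $H$, since its distance to the rational subspace $V$ tends to zero. If $V$ were not orthogonal to $(1,\alpha)$, the functional $\bm x\mapsto\bm x\cdot(1,\alpha)$ on $V$ would have the irrational kernel $\R\bm\ell$. The second bound would then contradict Theorem~\ref{thm:schmidt} with $s=2$.

\emph{Step 2: a linear section.} The forms in $V$ cut out a rational subspace $U\subseteq\PP^n$ of codimension $2$. It contains $\alpha$ and lies in the tangent hyperplane at $\alpha$. Hence $F|_U$ has multiplicity at least $d-1$ at $\alpha$, and so at every conjugate of $\alpha$. Let $U_0\subseteq U$ be the span of these conjugates, a rational subspace of positive dimension. If $U_0\subseteq X$, the classical Dirichlet theorem in $U_0$ gives infinitely many approximations with error $O(1/q)$, and we are done.

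Let $d\ge6$, and suppose that three conjugates span a plane. Use them as its coordinate points. On this plane each partial derivative of $F|_U$ is a form of degree $d-1>3$ which has degree at most $1$ in each coordinate. It therefore vanishes, contradicting Lemma~\ref{lem:gauss}(i). So $U_0$ is a line, and it lies in $X$ because $2(d-1)>d$.

\emph{Step 3: quartics.} Let $d=4$. For $y$ in the direction space of $U\cap\R^n$ we have
\[
F(t,t\alpha+y)=tf_3(y)+f_4(y),
\]
with $f_i$ a real form of degree $i$. If $f_3=0$, then $X\cap U$ is a cone whose vertex contains all conjugates of $\alpha$, so $U_0\subseteq X$. Otherwise we apply Theorem~\ref{thm:box} to $F|_U$ with $r=2$, as Lemma~\ref{lem:gauss}(i) permits.

Suppose that $f_3$ is not the cube of a linear form. Its restriction to a general real line then has a simple real root, so $f_3$ has a nonsingular real zero $y_0$. Take
\[
A(t,y)=H(t,t\alpha+\delta y),\qquad\Delta=HY^3,\qquad G=tf_3(y),\qquad z_0=(1,y_0).
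\]
The covering radius is $O(1/Y)$, and $\Delta\le Y^5H^{-4\kappa}$ by~\eqref{eq:room}. So the second alternative of hypothesis (iv) holds.

Suppose instead that $f_3=\psi^3$, with $\psi$ a nonzero real linear form. Choose $\bm v$ with $\psi(\bm v)=1$. For $l\in\ker\psi$ take
\[
A(t,l,\sigma)=H(t,\ t\alpha+\delta l+\delta^{4/3}\sigma\bm v),\qquad\Delta=Y^4,\qquad G=t\sigma^3+f_4(l).
\]
The covering radius is $O(H^{-1}\delta^{-4/3})=o(1)$. The maximal rank of the Hessian of $f_4|_{\ker\psi}$ is at least $R=R(4,\theta,2)$. For otherwise, by Lemma~\ref{lem:fibre}, $X$ would contain a linear subspace of dimension $n-3-R>(n-1)/2$. Choose $l_0$ at which this rank is attained and $f_4(l_0)\ne0$, and let $z_0=(1,l_0,-f_4(l_0)^{1/3})$. Then $z_0$ is a nonsingular zero of $G$, and the first alternative of (iv) holds.

In both cases hypothesis (i) is immediate. For arbitrarily large $H$ we obtain $\bm p/q\in X$ with $q\le2H$ and $\norm{\alpha-\bm p/q}\ll H^{-\theta}$.
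\end{proof}

\section{Proof of Theorem~\ref{thm:sharp}}

For (i), take $F=x_1^d-2x_0^d+x_2^d+\dots+x_n^d$ and $\alpha=(2^{1/d},0,\dots,0)$. If $\bm p/q\in X$ is near $\alpha$, then
\[
|p_1/q-2^{1/d}|\ll\norm{\alpha-\bm p/q}^d .
\]
By Roth's theorem the left side is $\gg_\varepsilon q^{-2-\varepsilon}$.

For (ii), put $j=(d+1)/2$, an even integer. Let $\xi_1,\xi_2,\xi_3$ be the cube roots of $2$, with $\xi_1$ real, and let $P_i=(1,\xi_i,\xi_i^2,0,\dots,0)$. Let $L_1,L_2,L_3$ be the linear forms in $x_0,x_1,x_2$ dual to these vectors. We use $L_1,L_2,L_3,x_3,\dots,x_n$ as coordinates.

Let $\mathcal L$ be the space of forms of degree $d$ whose restriction to $x_n=0$ has degree at most $j-1$ in each $L_i$. It is defined over $\Q$, because the Galois group permutes the $L_i$. It contains all multiples of $x_n$, the powers $x_i^d$ for $i\ge3$, and $L_1^{j-1}L_2^{j-1}L_3$ with its permutations.

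We claim that a general member of $\mathcal L$ is nonsingular. The base locus lies in the triangle
\[
x_3=\dots=x_n=0,\qquad L_1L_2L_3=0,
\]
and by Bertini's theorem only points $P$ of this triangle need be considered. At each of them, $\partial F/\partial x_n(P)=0$ is a nontrivial linear condition on $\mathcal L$. If $P$ is not a vertex, and say $L_3(P)=0$, then $\partial F/\partial L_3(P)=0$ is a second, independent condition. The triangle has dimension one and three vertices. So the forms singular at some point of it lie in a proper subvariety of $\mathcal L$, proving the claim.

For real $F\in\mathcal L$, the coefficient of $L_1^{j-1}$ in $F|_{x_n=0}$ is a real form of degree $j$ in
\[
y=(\operatorname{Re}L_2,\operatorname{Im}L_2,x_3,\dots,x_{n-1}).
\]
It is positive definite for the member
\[
L_1^{j-1}(L_2L_3+x_3^2+\dots+x_{n-1}^2)^{j/2},
\]
and definiteness is an open condition. We may therefore choose an integral nonsingular $F\in\mathcal L$ for which this coefficient is positive definite.

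Let $\alpha$ be the irrational point $P_1$. Near it, in the chart $L_1=1$, we have $F|_{x_n=0}\asymp\norm y^j$. Also $\partial F/\partial x_n\ne0$ there, by smoothness. So the real points of $X$ near $\alpha$ satisfy $|x_n|\asymp\norm y^j$. A rational point $\bm p/q\in X$ near $\alpha$ is different from $\alpha$, and hence has $p_n\ne0$. Therefore
\[
\frac1q\le\frac{|p_n|}q\ll\norm{\alpha-\frac{\bm p}q}^{j},
\]
which proves (ii).\qed

\end{document}
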